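\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\om}{\omega}
\newcommand{\CPbar}{\overline{\CC P}{}^2}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title[Non-orientable Lagrangians and real K3 surfaces]{Non-orientable Lagrangians, real K3 surfaces, and the minimal genus problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which non-orientable surfaces embed as Lagrangians in a given mod $2$ homology class of a rational $4$-manifold with $b_2\le 10$, for every symplectic form. The answer is a congruence together with an inequality in the intersection lattice. We apply it to compute the minimal genus in $S^2\times S^2$ as a function of the ratio of areas, which proves a conjecture of Evans. The Lagrangians are obtained from real curves on K3 surfaces by maximizing an area.
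\end{abstract}

\maketitle

\noindent{\bf MSC classes:} 53D12, 53D35, 57K41, 14J28, 14P25

\section{Introduction}

Spaces of Lagrangian spheres and projective planes in $4$-manifolds have been studied extensively, see for example \cite{LW}, and \cite{HPW} where the space of Lagrangian $\RR P^2$ in $T^*\RR P^2$ is shown to be weakly contractible. For surfaces of higher genus it has not been known when such a space is non-empty, even in $S^2\times S^2$. An orientable Lagrangian in a rational $4$-manifold is a sphere or a null-homologous torus, so the question concerns the surfaces $N_k=\#^k\RR P^2$. Finding the smallest $k$ which occurs in a given mod $2$ homology class, for a given symplectic form, is the \emph{minimal genus problem} of \cite{Ev}. Here we solve it for $S^2\times S^2$ and for $\CC P^2\#n\CPbar$ with $n\le 9$.

We identify homology with cohomology, and write $c_1$ and $\om$ for the Chern class and the symplectic class of $(X,\om)$. For $\alpha\in H_2(X;\ZZ_2)$, let $\alpha^2\in\ZZ/4$ be the square of any integral lift. We call $y\in H_2(X;\ZZ)$ \emph{$\alpha$-admissible} if
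\[
y\equiv \alpha+c_1 \pmod 2\qquad\text{and}\qquad |y\cdot\om|\le c_1\cdot\om .
\]

\begin{theorem}\label{thm:main}
Let $(X,\om)$ be a rational symplectic $4$-manifold with $b_2(X)\le 10$, let $\alpha\in H_2(X;\ZZ_2)$ and let $k\ge1$. The class $\alpha$ is represented by an embedded Lagrangian $N_k$ if and only if
\begin{enumerate}
\item[(i)] $k\equiv 2-\alpha^2 \pmod 4$, and
\item[(ii)] $k\ge y^2-c_1^2+6$ for every $\alpha$-admissible class $y$.
\end{enumerate}
\end{theorem}

Condition (i) is Audin's congruence \cite{Au}. Condition (ii) is a finite check, because the intersection form is negative definite on $\om^\perp$. It is necessary for any number of blow-ups:

\begin{theorem}\label{thm:lower}
Let $(X,\om)$ be a rational symplectic $4$-manifold with $c_1\cdot\om>0$. Then every embedded Lagrangian $N_k$ in the class $\alpha$ satisfies {\rm(ii)}.
\end{theorem}

The hypothesis $c_1\cdot\om>0$ is automatic for $b_2\le10$, by the light cone lemma. We do not know whether (i) and (ii) remain sufficient for $b_2\ge 11$.

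The obstructions known to us beyond (i) concern $k\le2$. Shevchishin \cite{Sh} and Nemirovski \cite{Ne} proved that a Lagrangian Klein bottle in a rational $4$-manifold is non-zero in mod $2$ homology. This is the case $y=c_1$ of (ii), and we use it rather than reprove it. Shevchishin and Smirnov \cite{SS} found a triangle inequality for $\RR P^2$ in a triple blow-up, and Adaloglou and Evans \cite{AE} decided when a factor of $S^2\times S^2$ is represented by a Klein bottle. As for constructions, Givental \cite{Gi} embedded $N_6,N_{10},\dots$ in $\RR^4$, and Dai, Ho and Li \cite{DHL} studied the problem in which $\om$ is allowed to vary; see also \cite{FW}. In the class of the larger factor of $S^2\times S^2$, Evans \cite{Ev} built Lagrangians whose genus grows linearly with the ratio of areas, and conjectured that the minimal genus tends to infinity. We obtain its exact value.

\begin{cor}\label{cor:quadric}
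Let the factors $a$ and $b$ of $S^2\times S^2$ have areas $\lambda\ge1$ and $1$. The smallest $k$ for which a Lagrangian $N_k$ represents $a$, $a+b$, $b$ or $0$ is, respectively,
\[
4\Big\lfloor\frac{\lambda}{2}\Big\rfloor+2,\qquad 4\Big\lfloor\frac{\lambda+1}{2}\Big\rfloor,\qquad 2,\qquad 6 .
\]
\end{cor}

In the first part of the paper we prove Theorem~\ref{thm:lower}. A Donaldson hypersurface disjoint from the Lagrangian \cite{AGM} reduces it to a smooth statement. This is proved in the appendix, by combining Strle's adjunction inequality \cite{St} with a surgery that Batson \cite{Ba} used to bound non-orientable slice genus. For related bounds in definite manifolds see \cite{LRS}.

In the second part we construct the Lagrangians. We write $X$ as the quotient of a K3 surface by an involution, which becomes a real structure after a hyperk\"ahler rotation. This use of rotation is due to Donaldson \cite{Do}, see also \cite{DIK}. A smooth real curve without real points then descends to a Lagrangian in $X$. To find one, we maximize the area of the region where a real section of a line bundle is positive. If no section is positive everywhere, then the curve of a maximizer is cut in two by its real locus, and a half of it produces a class $y$ violating (ii). The cycle used here goes back to Arnold \cite{Ar}, and areas of regions in real K3 surfaces were studied by Itenberg and Mikhalkin \cite{IM}.

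In the last part we evaluate (ii) in three families of examples.

\section{Lower Bounds for the Genus}\label{sec:lower}

We use the following smooth result, whose proof is given in the appendix.

\begin{prop}\label{prop:smooth}
Let $X$ be a closed, oriented, simply connected smooth $4$-manifold with $b^+=1$. Let $L\subset X$ be an embedded $N_k$ with normal Euler number $k-2$, and let $\Sigma\subset X\setminus L$ be a closed, connected, oriented surface with $\Sigma^2>0$. If $y\in H_2(X;\ZZ)$ satisfies
\[
y\equiv [L]+w_2(X)\pmod 2,\qquad |y\cdot\Sigma|<\chi(\Sigma)+\Sigma^2,
\]
then $y^2\le \sigma(X)+k+2$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $L$ be the Lagrangian and let $y$ be $\alpha$-admissible. The normal Euler number of $L$ is $-\chi(L)=k-2$, and $c_1^2=\sigma(X)+8$.

If $y=\pm c_1$, then $\alpha=0$. Hence $k\equiv2\pmod 4$ by Audin's congruence, and $k\ne2$ by \cite{Sh,Ne}. So $k\ge6$, which is (ii).

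Now let $y\ne\pm c_1$. Since $H^2(L;\RR)=0$, there is a basis of $H^2(X;\RR)$ represented by closed forms vanishing near $L$. So every class close to $[\om]$ contains a symplectic form close to $\om$ for which $L$ is Lagrangian. The numbers $(c_1\pm y)\cdot\om$ are non-negative, at most one of them vanishes, and the classes $c_1\pm y$ are non-zero. After perturbing and rescaling we may therefore assume that $[\om]$ is integral and that
\[
|y\cdot\om|<c_1\cdot\om .
\]

By Auroux--Gayet--Mohsen \cite{AGM}, for some $N>0$ the class $N[\om]$ is represented by a closed symplectic surface $\Sigma$ disjoint from $L$. Each component $\Sigma'$ of $\Sigma$ has $\Sigma'^2=N\om\cdot\Sigma'>0$, so $b^+=1$ forces $\Sigma$ to be connected. The adjunction formula gives
\[
\chi(\Sigma)+\Sigma^2=c_1\cdot\Sigma>|y\cdot\Sigma| .
\]
Proposition~\ref{prop:smooth} now yields $y^2\le c_1^2+k-6$.
\end{proof}

\section{Real Curves on K3 Surfaces}\label{sec:real}

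In this section $Y$ is a K3 surface, not necessarily projective, with an anti-holomorphic involution $\iota$ whose fixed set $D$ is non-empty and connected. We fix a holomorphic $2$-form $\Omega\neq0$ with $\iota^*\Omega=\overline\Omega$. It restricts to an area form on $D$, and this orients $D$.

Let $\Aa$ be a holomorphic line bundle to which $\iota$ lifts as an anti-linear involution, and let $A=c_1(\Aa)$. We denote by $V$ the space of real, that is invariant, sections, so that $H^0(\Aa)=V\otimes\CC$. We make two assumptions.
\begin{enumerate}
\item[(H1)] $V\ne0$, and the real line bundle over $D$ formed by the fixed vectors of $\Aa$ is trivial.
\item[(H2)] Every non-zero $\iota$-invariant effective divisor has class $mA$ for some integer $m\ge1$.
\end{enumerate}
After choosing a trivialization, elements of $V$ become real functions on $D$. By (H2), the divisor of a non-zero real section is either a reduced irreducible curve or a sum $C+\iota(C)$ of two distinct such curves.

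\begin{prop}\label{prop:alternative}
If every element of $V$ has a zero on $D$, then there is a class $Z\in H_2(Y;\ZZ)$ such that
\[
Z-\iota_*Z=A,\qquad Z\cdot([D]-\iota_*Z)=0,\qquad 0\le\int_Z\Omega\le\int_D\Omega .
\]
\end{prop}

We assume for the rest of the section that every element of $V$ has a zero on $D$. The function
\[
f(s)=\int_{\{s>0\}\subset D}\Omega
\]
on $V\setminus\{0\}$ is invariant under positive scaling. It is continuous, since a non-zero section vanishes on a null set of $D$. We fix a section $s$ at which $f$ is maximal. Let $\Cc$ be its divisor and $\widetilde\Cc$ the normalization.

\subsection{Residues}

A local section $\xi$ of $\Aa$ defines a meromorphic $1$-form $\eta_\xi$ on $\widetilde\Cc$ by $ds\wedge\eta_\xi=\xi\,\Omega$. This identifies $\Aa|_\Cc$ with the dualizing sheaf of $\Cc$. We recall some standard facts about reduced curves \cite[Chapter II]{BHPV}.

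For a singular point $q$ of $\Cc$, let $Q_q$ be the space of polar parts of the forms $\eta_\xi$ along the branches through $q$, where $\xi$ runs over germs at $q$. Put $Q=\bigoplus_qQ_q$. For each element of $Q_q$ the residues on the branches add up to zero. Every holomorphic form on these branches is of the form $\eta_\xi$, and such a $\xi$ vanishes at $q$. So evaluation at $q$ defines a non-zero functional $\ev_q$ on $Q_q$.

Since $H^1(\mathcal O_Y)=0$, every meromorphic form on $\widetilde\Cc$ with polar part in $Q$ is $\eta_\xi$ for a global section $\xi$. Polar parts can be prescribed freely on a compact Riemann surface, subject only to the residue theorem. This proves:

\begin{lemma}\label{lem:polar}
If $\Cc$ is irreducible, then $H^0(\Aa)\to Q$ is onto. If $\Cc=C+\iota(C)$, its image is the kernel of the functional which adds up the residues on $C$.
\end{lemma}

In particular, if $\Cc$ is irreducible, a real section can take any prescribed real values at the singular points lying on $D$.

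\subsection{The curve of a maximizer}

\begin{lemma}\label{lem:isolated}
Every singular point of $\Cc$ on $D$ is isolated in $\Cc\cap D$.
\end{lemma}

\begin{proof}
If $\Cc=C+\iota(C)$, then $\Cc\cap D\subset C\cap\iota(C)$ is finite. Otherwise choose $\xi\in V$ positive at all singular points on $D$, and replace $s$ by $s+\epsilon\xi$ with $\epsilon>0$ small. Near those points the positive region can only grow. Away from them the zeros of $s$ are regular, so the area lost is $O(\epsilon)$.

Suppose a singular point $p$ is not isolated. Then an arc of regular zeros of $s$ tends to $p$, and on it $|ds|$ is at most a constant times the distance to $p$. Hence the integral of $|\eta_\xi|$ over the arc diverges. The area gained along a compact piece $\beta$ of the arc, close to $p$, is $\epsilon\int_\beta|\eta_\xi|+o(\epsilon)$. For $\beta$ long enough this exceeds the loss, which contradicts the maximality of $f(s)$.
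\end{proof}

Thus $\Cc\cap D=\Gamma\sqcup S$, where $\Gamma$ is a union of circles of smooth points and $S$ is a finite set of singular points. The fixed set of $\iota$ on $\widetilde\Cc$ is $\Gamma$. Let $D_+$ and $D_-$ be the closures of $\{s>0\}$ and $\{s<0\}$, and orient $\Gamma$ as $\partial D_-$. Near each point of $S$ the function $s$ has a fixed sign. Let $S_+\subset S$ be the set of points near which $s\ge0$.

\begin{lemma}\label{lem:halves}
The complement $\widetilde\Cc\setminus\Gamma$ has two components, exchanged by $\iota$, whose closures $\Cc_\pm$ can be labelled so that $\partial\Cc_+=\Gamma$. If $\rho$ is the functional on $Q$ which adds up the residues in $\Cc_+$, then
\begin{equation}\label{eq:relation}
2\pi i\,\rho=-\kappa\sum_{p\in S_+}\lambda_p\ev_p
\end{equation}
for some $\lambda_p\ge0$ and $\kappa\in\CC^*$. If $\Gamma\ne\emptyset$, we can take $\kappa=1$.
\end{lemma}

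\begin{proof}
Suppose first that $\Gamma=\emptyset$. As $D$ is connected and $f(s)$ is maximal, $s\ge0$ on $D$ and $S=S_+\neq\emptyset$. If some $\xi\in V$ were positive on $S$, then $s+\epsilon\xi$ would have no zeros on $D$. So the image of $V$ in $\RR^S$ misses the open positive orthant. By separation, some non-zero combination $\sum\lambda_p\ev_p$ with $\lambda_p\ge0$ vanishes on $V$, hence on $H^0(\Aa)$. Lemma~\ref{lem:polar} shows that $\Cc$ is reducible and that this combination is a non-zero multiple of $\rho$, where $\Cc_\pm$ are the two components of $\widetilde\Cc$.

Now let $\Gamma\ne\emptyset$, so that $\Cc$ is irreducible. Put $\ell(\xi)=\int_\Gamma\eta_\xi$. If $\xi\in V$ is positive on $S_+$, then passing to $s+\epsilon\xi$ loses no area near any point of $S$. Therefore
\[
f(s+\epsilon\xi)\ge f(s)+\epsilon\,\ell(\xi)+o(\epsilon),
\]
and so $\ell(\xi)\le0$. Since $V\to\RR^{S_+}$ is onto, it follows that
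\[
\ell=-\sum_{p\in S_+}\lambda_p\ev_p,\qquad\lambda_p\ge0,
\]
on $V$, and hence on $H^0(\Aa)$. In particular every holomorphic form on $\widetilde\Cc$ has zero period over $\Gamma$. So the oriented cycle $\Gamma$ is null-homologous in $\widetilde\Cc$, and it separates. The fixed set of an anti-holomorphic involution of a connected Riemann surface can only separate it into two halves, which are exchanged and are each bounded by the whole fixed set. As $\Gamma$ is a boundary, it is the oriented boundary of one of these halves, which we call $\Cc_+$. The residue theorem gives $\ell=2\pi i\rho$ on $H^0(\Aa)$, and \eqref{eq:relation} follows because $H^0(\Aa)\to Q$ is onto.
\end{proof}

\begin{lemma}\label{lem:nodes}
Away from $\Gamma$, the images of $\Cc_+$ and $\Cc_-$ meet exactly at the points of $S$, and $S=S_+$. Each of these points is an ordinary node. After possibly exchanging $\Cc_\pm$ when $\Gamma=\emptyset$, at each of them the branch in $\Cc_-$ meets $D$ transversely with sign $-1$.
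\end{lemma}

\begin{proof}
Since $\iota$ exchanges the halves, every point of $S$ has branches in both. Conversely, let $q$ be any singular point with branches in both halves. Factor $s=c_+c_-$ near $q$ accordingly. The restriction $\rho_q$ of $\rho$ to $Q_q$ is, up to a non-zero constant, the Grothendieck residue of $\xi\,\Omega/(c_+c_-)$. By the local duality theorem \cite[Chapter 5, \S1]{GH}, the largest ideal of germs annihilated by $\rho_q$ is $(c_+,c_-)$.

In particular $\rho_q\ne0$. So \eqref{eq:relation} gives $q\in S_+$ and $\lambda_q>0$. It also shows that $\rho_q$ annihilates the maximal ideal, which must then equal $(c_+,c_-)$. Hence $q$ is an ordinary node.

Choose holomorphic coordinates $(u,v)$ at $q$, real on $D$, in which $s=u^2+v^2$ and $\Omega=h\,du\wedge dv$ with $h(0)>0$. The branch in $\Cc_+$ is $\{v=\varepsilon iu\}$ with $\varepsilon=\pm1$. On it
\[
\eta_\xi=\frac{\xi h\,dv}{2u}=\frac{\varepsilon i\,\xi h\,du}{2u},\qquad\text{so}\qquad 2\pi i\,\rho_q=-\pi\varepsilon h(0)\ev_q .
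\]
Comparing with \eqref{eq:relation}, we see that $\kappa$ is real and that $\varepsilon$ is its sign, at every $q$. If $\Gamma\neq\emptyset$ then $\kappa=1$, and otherwise we may exchange the halves. So we may assume $\varepsilon=1$.

The branch in $\Cc_-$ is then $\{v=-iu\}$. In the coordinates $(\operatorname{Re}u,\operatorname{Im}u,\operatorname{Re}v,\operatorname{Im}v)$ it has the oriented basis $(1,0,0,-1)$, $(0,1,1,0)$, while $D$ has the oriented basis $(1,0,0,0)$, $(0,0,1,0)$. The determinant of these four vectors is $-1$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:alternative}}

Consider the cycles
\[
Z=\Cc_++D_+,\qquad Z'=\Cc_-+D_- .
\]
The involution $\iota$ reverses the orientation of $\Cc$, so $\iota_*Z=-\Cc_-+D_+$. Thus $Z-\iota_*Z=A$ and $Z'=[D]-\iota_*Z$. Since $\Omega$ vanishes on $\Cc$, the integral $\int_Z\Omega=f(s)$ lies between $0$ and $\int_D\Omega$.

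It remains to show that $Z\cdot Z'=0$. By Lemma~\ref{lem:nodes}, the two cycles meet only along $\Gamma$ and at $S$. Along $\Gamma$, the surfaces $\Cc$ and $D$ intersect cleanly. So $\Gamma$ has a neighborhood $\Gamma\times\RR^3$ in which $Z$ is the product of $\Gamma$ with the positive halves of the first two axes, and $Z'$ is the product of $\Gamma$ with their negative halves. A small push of $Z$ in the direction $(1,1,0)$ removes this intersection. At a point of $S$, the cycle $Z'$ consists of one branch of the node, and $Z$ consists of the other branch together with $D$. The local contribution is $1-1=0$. \qed

\section{Construction of the Lagrangians}\label{sec:construction}

We now prove Theorem~\ref{thm:main}. Necessity follows from Audin's congruence and Theorem~\ref{thm:lower}, so we assume (i) and (ii). If $\alpha=0$, then $c_1$ is admissible and $k\in\{6,10,\dots\}$. Givental's surfaces \cite{Gi}, scaled into a Darboux ball, settle this case. From now on $\alpha\ne0$.

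Let $M=H_2(X;\ZZ)$ have rank $r\le10$. We need two known facts.
\begin{enumerate}
\item[(F1)] If $E\in M$ and $E^2=-1$, then $\om\cdot E\ne0$.
\item[(F2)] If $(X',\om')$ is rational, then every isometry $H_2(X';\ZZ)\to M$ taking $[\om']$ to $[\om]$ is induced by a symplectomorphism.
\end{enumerate}
Indeed, for $r\le10$ every isometry is induced by a diffeomorphism \cite{Wa}. In particular each class of square $-1$ is represented by a smooth sphere, and (F1) follows from the description of the symplectic cone in \cite{LL}. Fact (F2) follows from the uniqueness of cohomologous forms \cite{McD,LL} and the description of the homological action of symplectomorphisms in \cite{LW}.

\subsection{A class in the K3 lattice}

Let $\Lambda$ be the K3 lattice, let $U$ be the hyperbolic plane with its standard isotropic basis $e_1,e_2$, and let $M(2)$ be $M$ with its form doubled. As $r\le10$, there is a primitive embedding $M(2)\to\Lambda$ \cite[Theorem 1.12.4]{Ni1}. We write it as $x\mapsto\hat x$. Let $\Lambda^+$ be its image and $\Lambda^-$ the orthogonal complement, which has signature $(2,20-r)$. Since the dual of $\Lambda^+$ is $\frac12\Lambda^+$, the map $\tau$ equal to $\pm1$ on $\Lambda^\pm$ is an isometry of $\Lambda$.

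We have a splitting $\Lambda^-=U\oplus N$. For $r\le9$ this is \cite[Corollary 1.13.5]{Ni1}. For $r=10$ the classification of $2$-elementary lattices \cite[Theorem 3.6.2]{Ni1} gives $\Lambda^-\cong U\oplus M(2)$.

\begin{lemma}\label{lem:lattice}
There is a primitive $A\in\Lambda^-$ with $A^2=2k-4$ such that, for $z\in M$,
\begin{equation}\label{eq:glue}
\tfrac12(A+\hat z)\in\Lambda\quad\Longleftrightarrow\quad z\equiv\alpha\pmod 2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $x\in M$ lift $\alpha$. The projection of $\Lambda$ to the dual of $\Lambda^+$ is onto, so $\frac12(A_0+\hat x)\in\Lambda$ for some $A_0\in\Lambda^-$. The $U$-component of $A_0$ is divisible by $2$, so we may take $A_0\in N$. Since $\Lambda$ is even, $A_0^2\equiv-2x^2\pmod 8$, and by (i) this is $2k-4$ modulo $8$. Hence $A=A_0+2e_1+2me_2$ has square $2k-4$ for a suitable integer $m$. It satisfies \eqref{eq:glue} because $\Lambda^+$ is primitive. It is not divisible by an odd prime, and it is not divisible by $2$ because $z=0$ does not satisfy \eqref{eq:glue}.
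\end{proof}

\subsection{$X$ as the quotient of a K3 surface}

Put $\theta_1=\hat\om\in\Lambda^+\otimes\RR$. The vectors of positive square form a non-empty open subset of $A^\perp\subset\Lambda^-\otimes\RR$. So we can choose $\theta_3$ there with $\theta_3^2=\theta_1^2$ and
\begin{equation}\label{eq:generic}
\Lambda^-\cap\theta_3^\perp=\ZZ A .
\end{equation}
The space $\theta_3^\perp\subset\Lambda^-\otimes\RR$ is Lorentzian. We choose $\theta_2$ in it with $\theta_2^2=\theta_1^2$ and $\theta_2\cdot A>0$.

If $\delta\in\Lambda$ is orthogonal to $\theta_2$ and $\theta_3$, then so is $\delta-\tau\delta\in\Lambda^-$, which must vanish. Thus $\delta\in\Lambda^+$. If moreover $\delta^2=-2$, then $\theta_1\cdot\delta\ne0$ by (F1). By the surjectivity of the period map \cite[Chapter VIII]{BHPV}, there is a marked K3 surface $(Y,I)$ with period $\theta_2+i\theta_3$ and K\"ahler class $\theta_1$. By the Torelli theorem, $\tau$ is induced by a holomorphic involution $\iota$, and $\iota$ changes the sign of the holomorphic $2$-form.

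The fixed set of such an involution is determined by $\Lambda^+$ \cite[Theorem 4.2.2]{Ni2}. Here $\Lambda^+$ has rank $r$ and discriminant group $\ZZ_2^r$, and it is not the Enriques lattice since $M$ is odd when $r=10$. So the fixed set is a smooth connected curve $D$, of genus $11-r$, and $Y/\iota$ is a rational surface. Let $\pi$ be the quotient map. The transfer $\pi^!$ embeds $H_2(Y/\iota;\ZZ)(2)$ in $\Lambda^+$ with finite index. Both lattices have discriminant $\pm2^r$, so this is an isomorphism.

By Yau's theorem, $\theta_1$ contains a unique Ricci-flat K\"ahler form $\om_1$, which is therefore $\iota$-invariant. By the equivariant neighborhood theorem, $\iota$ is near $D$ the rotation by $\pi$ in the fibers of a standard symplectic disk bundle. The map $te^{i\phi}\mapsto te^{2i\phi}/\sqrt2$ identifies $\CC/\pm1$ with $\CC$, symplectically away from the origin. Applying it in the fibers makes the quotient a smooth symplectic manifold $(X',\om')$, diffeomorphic to $Y/\iota$, with $\pi^*\om'=\om_1$ away from $D$. The isometry $H_2(X';\ZZ)\cong M$ given by the transfer takes $[\om']$ to $[\om]$. By (F2) we may identify $(X',\om')$ with $(X,\om)$ in such a way that $\pi^!x=\hat x$. Since $c_1(Y)=0$, the ramification formula reads
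\begin{equation}\label{eq:ramification}
[D]=\hat c_1 .
\end{equation}

\subsection{Hyperk\"ahler rotation}

Let $\om_2+i\om_3$ be the $I$-holomorphic form in the class $\theta_2+i\theta_3$. The Ricci-flat metric is K\"ahler for a second complex structure $J$, with K\"ahler form $\om_2$ and holomorphic $2$-form $\Omega=\om_1-i\om_3$. The isometry $\iota$ reverses $\om_2$ and $\om_3$. So it is anti-holomorphic for $J$, and $\iota^*\Omega=\overline\Omega$. From now on $Y$ carries the complex structure $J$.

The class $A$ is orthogonal to $\Omega$, so it is the Chern class of a unique holomorphic line bundle $\Aa$. As $\iota^*A=-A$, the involution has an anti-linear lift to $\Aa$. Since $D\ne\emptyset$, this lift can be scaled to be an involution.

\begin{lemma}\label{lem:hypotheses}
The bundle $\Aa$ satisfies {\rm(H1)} and {\rm(H2)}.
\end{lemma}

\begin{proof}
We have $A^2\ge-2$ and $\theta_2\cdot A>0$, so $V\ne0$ by Riemann--Roch. A loop in $D$ bounds a disk in $Y$. The disk and its mirror image form a sphere with class $B\in\Lambda^-$, and the first Stiefel--Whitney class of the real part of $\Aa$ takes the value $A\cdot B$ mod $2$ on the loop. For a lift $x$ of $\alpha$ we have $A\cdot B=(A+\hat x)\cdot B$, which is even by \eqref{eq:glue}. This proves (H1).

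The class of a non-zero invariant effective divisor lies in $\Lambda^-$, is orthogonal to $\theta_3$, and is positive on $\theta_2$. So (H2) follows from \eqref{eq:generic}.
\end{proof}

\begin{lemma}\label{lem:positive}
Some real section of $\Aa$ has no zeros on $D$.
\end{lemma}

\begin{proof}
If not, let $Z$ be given by Proposition~\ref{prop:alternative}, and write $Z+\iota_*Z=\hat z$ with $z\in M$. Then $2Z=\hat z+A$, so $z\equiv\alpha$ by \eqref{eq:glue}. Put $y=z-c_1$. We have $\int_Z\Omega=z\cdot\om$ and, by \eqref{eq:ramification}, $\int_D\Omega=2c_1\cdot\om$. Hence $|y\cdot\om|\le c_1\cdot\om$, and $y$ is $\alpha$-admissible. Moreover
\[
0=4Z\cdot([D]-\iota_*Z)=(\hat z+A)\cdot(2\hat c_1-\hat z+A)=2(c_1^2-y^2)+2k-4 .
\]
Thus $y^2-c_1^2+6=k+4$, which contradicts (ii).
\end{proof}

\begin{lemma}\label{lem:smooth}
There is a smooth, connected, $\iota$-invariant curve $\Cc\subset Y\setminus D$ in the class $A$.
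\end{lemma}

\begin{proof}
The real sections without zeros on $D$ form a non-empty open subset of $V$. Let $\Cc$ be the divisor of one of them.

Suppose $k=1$, so that $A^2=-2$. If $\Cc=C+\iota(C)$, then $\iota$ acts freely on $C\cap\iota(C)$. So $C\cdot\iota(C)$ is even, and $A^2\equiv0\pmod 4$, which is false. Hence $\Cc$ is irreducible of arithmetic genus $0$, and so it is smooth.

Suppose $k\ge2$, so that $h^0(\Aa)\ge2$. The fixed part of $|\Aa|$ is $\iota$-invariant and is not the whole divisor, so it is empty by (H2). Then $|\Aa|$ has no base points. This is clear if $A^2=0$, and it is \cite[Corollary 3.2]{SD} if $A^2>0$. Open subsets of $V$ are Zariski dense in $H^0(\Aa)$, so by Bertini's theorem we can take $\Cc$ smooth. If it were a disjoint union $C\sqcup\iota(C)$, then $[C]-[\iota(C)]$ would be a $(1,1)$-class of square $A^2\ge0$ orthogonal to the K\"ahler class. It would vanish by the Hodge index theorem, and $A$ would be divisible by $2$. So $\Cc$ is connected.
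\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The form $\om_1=\operatorname{Re}\Omega$ vanishes on $\Cc$, and $\iota$ acts on $\Cc$ freely, reversing its orientation. So $L=\Cc/\iota$ is an embedded, connected, non-orientable Lagrangian in $(X,\om)$. We have $\chi(L)=\frac12\chi(\Cc)=-\frac12A^2=2-k$, so $L\cong N_k$.

To find its class, triangulate $X$ so that $L$ and $\pi(D)$ are subcomplexes. Choose one lift of each triangle of $L$, with the complex orientation, and let $R$ be the sum of these lifts. Then $R-\iota_*R=\Cc$. So $\partial R$ is $\iota$-invariant, and it is the transfer of a $1$-cycle in $L$. This $1$-cycle bounds a chain $T$ in $X$. The cycle $W=R-\pi^!T$ satisfies
\[
W-\iota_*W=A,\qquad W+\iota_*W=\pi^!\pi_*W,\qquad \pi_*W\equiv [L]\pmod 2 .
\]
Adding the first two identities and using \eqref{eq:glue}, we get $[L]=\alpha$.
\end{proof}

\section{Examples}\label{sec:examples}

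Writing $y=x+c_1$ gives $y^2-c_1^2\equiv-\alpha^2\pmod4$. So the right hand side of (ii) always satisfies the congruence (i), and it imposes a condition only when it is at least $5$.

\begin{proof}[Proof of Corollary~\ref{cor:quadric}]
Here $c_1=2a+2b$ and $c_1^2=8$. For $y=pa+qb$, condition (ii) reads $k\ge2pq-2$, so we may assume $p,q>0$. The inequality $\lambda p+q\le2\lambda+2$ leaves three possibilities:
\[
p=1,\ q\le\lambda+2;\qquad p=2,\ q\le2;\qquad (p,q)=(3,1),\ \lambda=1 .
\]
For $\alpha=a$, $a+b$, $b$, $0$, the product $pq$ is therefore largest at
\[
\big(1,\,2\lfloor\lambda/2\rfloor+2\big),\qquad \big(1,\,2\lfloor(\lambda+1)/2\rfloor+1\big),\qquad(2,1),\qquad(2,2),
\]
respectively. The stated values follow from Theorem~\ref{thm:main}.
\end{proof}

The triangle inequality of \cite{SS} is the first of a family of polygon inequalities.

\begin{cor}
Let $X$ be the blow-up of $\CC P^2$, with lines of area $1$, at $n$ balls of sizes $a_1\ge\dots\ge a_n$, where $3\le n\le9$ and $\sum a_i^2\le\frac16$. The minimal genus in the class $E_1+\dots+E_n$ is $n-2$ if $a_1<a_2+\dots+a_n$, and $n+2$ otherwise.
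\end{cor}

\begin{proof}
Up to sign, an admissible class is $y=dH-2\sum m_iE_i$, with $H$ the class of a line and $d>0$ odd. Condition (ii) reads $k\ge y^2+n-3$. The class $y=H$ is admissible and gives $k\ge n-2$. Suppose an admissible $y$ has $y^2>1$, so that $d\ge3$. If $d\ge5$, then $2\sum m_ia_i>d-3$, and the Cauchy--Schwarz inequality gives $y^2<d^2-6(d-3)^2\le1$. So $d=3$ and $\sum m_i^2\le1$. The only such classes which can be admissible are $3H-2E_i$. They have square $5$, and they are admissible exactly when $2a_i\ge\sum_j a_j$.
\end{proof}

For monotone forms there are almost no obstructions.

\begin{cor}
If $[\om]=c_1$, then every pair $(\alpha,k)$ satisfying {\rm(i)} is realized by a Lagrangian, with two exceptions: $\alpha=0$, $k=2$, and, when $c_1^2=1$, $\alpha=w_2(X)$, $k=1$.
\end{cor}

\begin{proof}
Let $d=c_1^2>0$. An admissible $y$ imposes a condition only if $y^2\ge d-1$. By the Hodge index inequality, $d\,y^2\le(y\cdot c_1)^2\le d^2$. If $y^2=d$, then $y=\pm c_1$, which gives the first exception. If $y^2=d-1$, then $|y\cdot c_1|\le d-1$ by parity. This forces $d=1$ and $y=0$, which gives the second.
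\end{proof}

\begin{remark}
For $\alpha=w_2(X)$ and $b_2\le10$, the class $y=0$ is admissible for every form. So the second exception persists when $\om$ varies (compare \cite{DHL}). It can also be seen from the Guillou--Marin congruence \cite{GM}.
\end{remark}

\appendix
\section{Surgery on a Crosscap}

We prove Proposition~\ref{prop:smooth}, using the following case of \cite[Theorem B]{St}.

\begin{theorem}[Strle]\label{thm:strle}
Let $X'$ be a closed, connected, oriented smooth $4$-manifold with $b_1=0$ and $b^+=2$. Let $\Sigma_1,\Sigma_2\subset X'$ be disjoint closed, connected, oriented surfaces of positive square. If $c$ is a characteristic class with $c^2>\sigma(X')$, then $\chi(\Sigma_i)+\Sigma_i^2\le|c\cdot\Sigma_i|$ for at least one $i$.
\end{theorem}

Choose $j\in\{1,2\}$ so that $k+j=2g+1$ is odd. Take the connected sum of $L$ with $j$ copies of the standard $\RR P^2\subset S^4$ of normal Euler number $2$. The resulting surface $L'$ is disjoint from $\Sigma$ and homologous to $L$ mod $2$. Its normal Euler number is $e=k-2+2j$. It contains a one-sided circle $\gamma$ whose complement in $L'$ is orientable of genus $g$.

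Let $X^0$ be the complement of a thin tubular neighborhood $S^1\times B^3$ of $\gamma$, and let $X'=X^0\cup(D^2\times S^2)$. Since $X$ is simply connected, $X'$ is the connected sum of $X$ with an $S^2$-bundle over $S^2$, with fiber $\varphi=\{pt\}\times S^2$. Thus $b_1(X')=0$, $b^+(X')=2$ and $\sigma(X')=\sigma(X)$. The class $\varphi$ is primitive, and $\varphi^\perp$ consists of the classes represented in $X^0$.

\begin{lemma}[cf.\ \cite{Ba}]\label{lem:surgery}
For a suitable choice of coordinates on $S^1\times B^3$, the surface $L'\cap X^0$ can be capped by a disk in $D^2\times S^2$ to give an oriented surface $F$ of genus $g$ with $F^2=e+2$ and $F\cdot\varphi=\pm2$.
\end{lemma}

\begin{proof}
Write $B^3\subset\CC\times\RR$, and choose the coordinates so that $L'$ meets $S^1\times B^3$ in the M\"obius band $\{(z^2,tz,0):|z|=1,\ |t|\le1\}$. Let $h_\pm$ be diffeomorphisms from the unit disk to the two hemispheres of $S^2$ which are the identity on the equator and differ by the reflection of $\RR$. The disks $\{(z^2,h_\pm(z)):|z|\le1\}$ cap off $L'\cap X^0$ to orientable surfaces $F_\pm$ of genus $g$. Each meets $\varphi$ in two points of the same sign. With compatible orientations $F_+-F_-=\pm\varphi$, so $F_+^2-F_-^2=\pm4$.

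The numbers $F_\pm^2-e$ are differences of relative Euler numbers, and depend only on the oriented local model. The reflection of $\RR$ reverses the orientation of the model, preserves the M\"obius band and exchanges the disks. So these two numbers are opposite. Hence they are $2$ and $-2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:smooth}]
Put $n=F^2=k+2j>0$, so that $n-2g=j+1\ge2$. Orient $\varphi$ so that $F\cdot\varphi=2$. Represent $y$ by an oriented surface in $X^0$, and denote its class in $X'$ by $y$ too. For a surface $w\subset X^0$ we have
\[
(y+F)\cdot w\equiv(y+L')\cdot w\equiv w^2\pmod 2 .
\]
So $y+F+w_2(X')$ is orthogonal mod $2$ to $\varphi^\perp$, and it equals $0$ or $\varphi$ mod $2$. Therefore $c=y+F+m\varphi$ is characteristic for all $m$ of one parity.

The number $t=c\cdot F$ is congruent to $n$ mod $2$, and changing $m$ by $2$ changes it by $4$. So we can arrange that $t\in\{n-2g,\ n-2g-2\}$. Then
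\[
|c\cdot F|\le n-2g<\chi(F)+F^2 .
\]
The surface $\Sigma\subset X^0$ is disjoint from $F$ and $\varphi$, so also
\[
|c\cdot\Sigma|=|y\cdot\Sigma|<\chi(\Sigma)+\Sigma^2 .
\]
By Theorem~\ref{thm:strle}, $c^2\le\sigma(X)$. On the other hand $(c-F)^2=y^2$, and so
\[
c^2=y^2+2t-n\ge y^2+n-4g-4=y^2-k-2 .
\]
This proves the proposition.
\end{proof}

\end{document}
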